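\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\1}{{\bf 1}}
\newcommand{\Y}{{\mathcal Y}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large \bf Modular invariant characters and holomorphic vertex operator algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In this paper, we prove the converse of Zhu's modular invariance theorem in the holomorphic case:
a simple self-dual vertex operator algebra $V$ of CFT type whose character is invariant under
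$\tau\mapsto -1/\tau$ is $C_2$-cofinite, rational and holomorphic.
Neither finite generation nor unitarity is assumed.
The proof compares $V$ with $V\otimes V$ through orders of vanishing of two-point functions,
and it shows that $V/C_2(V)$ vanishes in all positive weights $n\ge 8c$, where $c$ is the central charge.
We also prove that a simple self-dual vertex operator algebra of CFT type with asymptotic dimension $A$
and asymptotic weight zero has at most $A^{-2}$ irreducible ordinary modules.
\end{abstract}

\section{Introduction}

The subject of this paper is the information about a vertex operator algebra $V=\bigoplus_{n\ge 0}V_n$
that is contained in its character
$$\chi_V(\tau)=q^{-c/24}\sum_{n\ge 0}(\dim V_n)q^{n},\qquad q=e^{2\pi i\tau}.$$
Suppose that $V$ is $C_2$-cofinite and holomorphic, the latter meaning that $V$ is rational and is its own
only irreducible module. Then Zhu's theorem (see \cite{Z}, \cite{DLM2}) gives
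\begin{equation}\label{eS}
\chi_V(-1/\tau)=\chi_V(\tau).
\end{equation}
Our aim is to prove the converse.

The question arises because two definitions of the same object are in use.
In physics, a meromorphic conformal field theory is a chiral algebra with a modular invariant partition function.
This is the starting point of Schellekens' list \cite{S} and of Witten's extremal theories \cite{W}.
The mathematical classification theorems (see \cite{DM2}, \cite{EMS}, \cite{HM}) start instead from
rationality and $C_2$-cofiniteness. Similarly, the uniqueness problem for the moonshine module \cite{FLM}
is formulated with a hypothesis on modules, and not just on the character.
Gaberdiel \cite{G} proposed that modular properties of characters should force relations in
$V/C_2(V)$ (see also \cite{GK}). As far as we know, it has remained open whether (\ref{eS}) forces $V$
to be rational, $C_2$-cofinite, or even finitely generated.

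The strongest criteria in the literature start from hypotheses on Zhu's algebra $A(V)$.
Dong, Gao, Ren and Zhu \cite{DGRZ} recently proved that a simple vertex operator algebra of CFT type
with finite-dimensional $A(V)$ is $C_2$-cofinite, provided that it is finitely strongly generated.
In \cite{DRXZ}, finite strong generation is replaced by unitarity.
McRae \cite{M} proved that a simple, self-dual, $C_2$-cofinite, $\N$-graded vertex operator algebra with
semisimple $A(V)$ is rational. In the direction from algebra to modular forms,
Zhu's results were extended to quasi-lisse vertex operator algebras in \cite{AK}.

Here we assume only that $V$ is simple, self-dual and of CFT type, and that its character converges.
For $t>0$, set
$$H(t)=\sum_{n\ge 0}(\dim V_n)e^{-nt},\qquad D(t)=\frac{H(t)}{H(2t)^2}.$$
We prove two inequalities. First (Theorem \ref{tC2}), for every $h\ge 1$,
$$V_h\not\subset C_2(V)\quad\Longrightarrow\quad D(2/h)>\frac{32}{31}.$$
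Second (Theorem \ref{tmodules}), the number $N$ of irreducible ordinary $V$-modules satisfies
$$N\le \liminf_{t\downarrow 0}D(t)^2,$$
with equality for lattice vertex operator algebras.
On the other hand, (\ref{eS}) implies $D(t)\le e^{ct/8}$.
From these facts we obtain the main result (Theorem \ref{tmain}): {\em the identity (\ref{eS}) holds
if and only if $V$ is $C_2$-cofinite and holomorphic, and in this case $V/C_2(V)$ vanishes in all positive weights
$n\ge 8c$.} In particular, every simple vertex operator algebra of central charge $24$ with character
$J=j-744$ is $C_2$-cofinite and holomorphic.

The method is as follows. To $a\otimes b\in V\otimes V$ we attach the vector $Y(a,1)Y(b,-1)\1$ in the
completion of $V$, and we study the lowest weight which occurs in it.
Placing a second pair of fields at $x$ and $-x$ gives a rational function of one variable.
Counting its zeros and poles shows that an element of weight $E$ in $V\otimes V$ appears, on average,
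in weight at most $2E$. This gives $D(t)\ge 1$.
When $D(t)$ is close to $1$, these leading terms fill up nearly all of $V$.
A functional on $V/C_2(V)$ of large weight, or a second irreducible module, would produce more
independent vectors than there is room for.

Several earlier ideas lie behind this. The injectivity of the two-point map for simple algebras goes back to
\cite{DM1}, and it is the two-point case of non-degeneracy in the sense of Etingof and Kazhdan \cite{EK}.
We need a quantitative form of it.
The behavior of characters as $t\downarrow 0$ is also used to prove $C_2$-cofiniteness in \cite{DGRZ}.
A key step there is a bound $H(t)\le e^{G/t}$ for certain simple M\"obius vertex algebras,
which is closely related to the inequality $D(t)\ge 1$.
The limit of $D(t)^2$ plays the part of the two-interval index of a conformal net \cite{KLM}, whose
relation to the asymptotics of characters is studied in \cite{KL}.
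None of these results is used in our proofs.

The sections are arranged as follows. Section 2 contains definitions, the known results that we use, and two
elementary lemmas. In Section 3, we introduce the two-point operators and estimate their orders of vanishing.
In Section 4, we prove the criterion for $C_2$-cofiniteness. In Section 5, we bound the number of irreducible
modules and prove the main theorem.

\section{Preliminaries}

In this section, we fix notation and collect some standard facts. General references are \cite{FHL} and \cite{LL}.
The ground field is $\C$, and $\N=\{0,1,2,\dots\}$.

From now on, $(V,Y,\1,\omega)$ is a vertex operator algebra of central charge $c$ which is
{\em simple, self-dual and of CFT type}. Thus $V=\bigoplus_{n\ge 0}V_n$, $V_0=\C\1$, $\dim V_n<\infty$, and
$V$ has a non-degenerate symmetric invariant bilinear form with $(\1,\1)=1$.
For a simple vertex operator algebra of CFT type, self-duality is equivalent to $L(1)V_1=0$ (see \cite{L}).
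We write $Y(a,z)=\sum_n a_nz^{-n-1}$, $T=L(-1)$ and $\varepsilon(v)=(\1,v)$.
Let $\overline{V}=\prod_nV_n$, with projections $P_n$ onto $V_n$, and let $V_{\le y}=\bigoplus_{n\le y}V_n$ for real $y$.
Functionals on $V_h$ are extended to $V$ and $\overline{V}$ by means of $P_h$.

For $k\ge 1$, let $Q_k$ be the kernel of $L(1)$ on $V_k$. As $L(1)V_1=0$, the representation theory of $sl_2$ gives
an orthogonal decomposition
\begin{equation}\label{edec}
V=\C\1\oplus\bigoplus_{k\ge 1,\ j\ge 0}T^jQ_k,
\end{equation}
where $T^j$ is injective on $Q_k$. In particular, the form is non-degenerate on each $Q_k$.

\begin{definition}
Let $C_2(V)$ be the span of the vectors $a_{-2}b$ for $a,b\in V$.
We call $V$ {\em $C_2$-cofinite} if $\dim V/C_2(V)<\infty$, and {\em rational} if every admissible
(that is, $\N$-gradable weak) $V$-module is completely reducible.
We call $V$ {\em holomorphic} if it is rational and every irreducible admissible $V$-module is isomorphic to $V$.
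\end{definition}

The subspace $C_2(V)$ is graded and contains $TV$. The quotient $V/C_2(V)$ is a graded commutative algebra
with product induced by $a_{-1}b$.
For homogeneous $a\in V$ put $o(a)=a_{\wt a-1}$, and extend $o$ linearly.
For a weak module $M$, let $\Omega(M)$ be the space of vectors killed by $a_n$ for all homogeneous $a$ and all $n\ge\wt a$.
Irreducible admissible modules are graded as $M=\bigoplus_{n\ge 0}M(n)$ with $M(0)\ne 0$.

We shall use the following known results.

\begin{thm}\label{tknown}
{\rm (1) (\cite{Z}, \cite{DLM1})} Zhu's algebra $A(V)$, a quotient space of $V$, acts on $\Omega(M)$ through $o$ for every
weak module $M$. The assignment $M\mapsto M(0)$ is a bijection from the isomorphism classes of irreducible
admissible $V$-modules to those of irreducible $A(V)$-modules.

{\rm (2) (\cite{DLM2}, \cite{ABD})} If $V$ is $C_2$-cofinite, then $\dim A(V)<\infty$ and every irreducible
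admissible module is ordinary.

{\rm (3) (\cite{Z}, \cite{DLM2})} If $V$ is $C_2$-cofinite and holomorphic, then $\chi_V$ converges on the upper half plane
and $\chi_V(-1/\tau)$ is a scalar multiple of $\chi_V(\tau)$.

{\rm (4) (\cite{L})} If $w$ is a vector in a weak module with $L(-1)w=0$, then $a_nw=0$ for $a\in V$, $n\ge 0$,
and $v\mapsto v_{-1}w$ is a module homomorphism.
\end{thm}

We say that $V$ has {\em convergent character} if $H(t)<\infty$ for all $t>0$.
In this case $D(t)=H(t)/H(2t)^2$ is defined.

\begin{lem}\label{lS}
If $V$ has convergent character and (\ref{eS}) holds, then $c$ is real and $D(t)\le e^{ct/8}$ for all $t>0$.
\end{lem}

\begin{proof}
For $\tau=it/2\pi$, the identity (\ref{eS}) reads
$$H(t)=\exp\left(\frac{\pi^2c}{6t}-\frac{ct}{24}\right)H(4\pi^2/t).$$
Since $H$ is positive, $c$ is real. We get
$D(t)=e^{ct/8}H(4\pi^2/t)/H(2\pi^2/t)^2$. The assertion follows because $H$ is non-increasing and $H\ge 1$.
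\end{proof}

Let $U_n$ $(n\in\N)$ be finite-dimensional vector spaces. For a nonzero $u=(u_n)\in\prod_nU_n$, let $\ord u$ be the least $n$
with $u_n\ne 0$, and call this $u_n$ the {\em leading term} of $u$. Put $\ord 0=\infty$ and $e^{-\infty}=0$.

\begin{lem}\label{ladapted}
Let $K$ be the union of finite-dimensional subspaces $K_{\le 0}\subset K_{\le 1}\subset\cdots$,
and let $\lambda:K\to\prod_nU_n$ be a linear map. There are a basis $\{X_i\}$ of $K$ and integers $E_i\ge 0$ such that
\begin{itemize}
\item[{\rm (a)}] for every $E$, the $X_i$ with $E_i\le E$ form a basis of $K_{\le E}$;
\item[{\rm (b)}] the leading terms of the nonzero $\lambda(X_i)$ are linearly independent.
\end{itemize}
In particular, $\sum_ie^{-t\ord\lambda(X_i)}\le\sum_n(\dim U_n)e^{-nt}$ for $t>0$.
\end{lem}

\begin{proof}
Filter $K_{\le E}$ by the subspaces on which $\ord\lambda\ge n$. This filtration has finitely many nonzero
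successive quotients, and it ends with the kernel of $\lambda$ on $K_{\le E}$.
The $n$-th quotient for $E-1$ embeds in the $n$-th quotient for $E$, and the latter embeds in $U_n$.
Proceeding by induction on $E$, extend the chosen bases of the quotients and of the kernel, and lift
the new basis vectors to $K_{\le E}$.
\end{proof}

Finally, for a rational function $F(x)$ let $\ord_pF$ be its order of vanishing at $p\in\C\cup\{\infty\}$.
If $F\ne 0$ has no poles outside $\{0,\infty,1,-1\}$ and $\ord_{\pm 1}F\ge -m$ for an integer $m$, then
\begin{equation}\label{edegree}
\ord_0F+\ord_\infty F\le 2m,
\end{equation}
because the orders of $F$ at all points add up to zero.

\section{Two-point operators $\Pi(X)$ and their orders}

In this section, we attach an operator $\Pi(X):V\to\overline{V}$ to each $X\in V\otimes V$,
and we bound the orders of $\Pi(X)\1$ and $\xi\circ\Pi(X)$.
We use freely the rationality, commutativity and associativity of products of vertex operators
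(see \cite[Chapter 3]{FHL}).

Set $W=V\otimes V=\bigoplus_{E\ge 0}W_E$, graded by total weight, and $W_{\le E}=\bigoplus_{n\le E}W_n$.
Let $X_E$ denote the component of $X\in W$ in $W_E$. Define a bilinear form on $W$ by
$$\beta(a\otimes b,\ a'\otimes b')=\varepsilon(Y(a',1)a)\,\varepsilon(Y(b',-1)b).$$

\begin{lem}\label{lbeta}
The form $\varepsilon(Y(a',1)a)$ is non-degenerate on each $V_k$, and $\beta$ is non-degenerate on each $W_E$.
\end{lem}

\begin{proof}
Choose an orthonormal basis of each $Q_k$, and let $B$ be the union of these bases and $\{\1\}$.
Let $a,a'\in B$ with $\wt a=k$. By invariance, $\varepsilon(Y(a',z)a)=\delta_{a,a'}(-1)^kz^{-2k}$.
Since $\varepsilon T=0$ and $[T,Y(v,z)]=Y(Tv,z)=\frac{d}{dz}Y(v,z)$, we obtain
$$\varepsilon(Y(T^{j'}a',z)T^ja)=\delta_{a,a'}(-1)^{k+j'}(2k)_{j+j'}\,z^{-2k-j-j'},$$
where $(m)_n=m(m+1)\cdots(m+n-1)$. By (\ref{edec}), the first form is diagonal with nonzero entries
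in the basis of $V_k$ formed by the nonzero vectors $T^ja$.

Likewise, $W_E$ is the $\beta$-orthogonal sum, over $(a,b)\in B\times B$, of the subspaces spanned by
the vectors $T^ja\otimes T^mb$ of weight $E$. If $a$ or $b$ is $\1$, such a subspace has dimension at most one,
and $\beta$ is non-degenerate on it. Otherwise, let $k=\wt a$ and $l=\wt b$.
After changing the signs of some rows and columns, the matrix of $\beta$ on this subspace has entries
$$(2k)_{j+j'}(2l)_{m+m'}=\frac{1}{\Gamma(2k)\Gamma(2l)}\int_0^\infty\!\!\int_0^\infty
(y^jz^m)(y^{j'}z^{m'})\,y^{2k-1}z^{2l-1}e^{-y-z}\,dy\,dz .$$
It is the Gram matrix of distinct monomials for a positive density, so it is invertible.
\end{proof}

For $\xi\in V_h^*$ and $a,b,v\in V$, the series $\xi(Y(a,z_1)Y(b,z_2)v)$ is the expansion of a rational function
with poles only at $z_1=0$, $z_2=0$ and $z_1=z_2$.

\begin{definition}
Define $\Pi(a\otimes b):V\to\overline{V}$ by letting $\xi(\Pi(a\otimes b)v)$ be the value of this rational function
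at $(z_1,z_2)=(1,-1)$, and extend $\Pi$ linearly to $W$. For $X\in W$ and $\xi\in V_h^*$, set
$$s(X)=\ord\,(\Pi(X)\1),\qquad l_\xi(X)=\ord\,(\xi\circ\Pi(X)),$$
where $\xi\circ\Pi(X)$ is regarded as an element of $V^*=\prod_nV_n^*$.
\end{definition}

Note that $\Pi(a\otimes b)\1=e^{-T}Y(a,2)b$.

Let $\xi\in V_h^*$ and $u\in V_g$. Let $X=a\otimes b\in W_E$ and $X'=a'\otimes b'\in W_{E'}$ with $a,b,a',b'$ homogeneous.
Denote by $R(z_1,z_2,z_3,z_4)$ the rational function whose expansion is
$\xi(Y(a,z_1)Y(b,z_2)Y(a',z_3)Y(b',z_4)u)$, and put
$$F_{\xi,u}(X,X';x)=x^{E'}R(1,-1,x,-x).$$
Extend $F_{\xi,u}$ bilinearly to $W\times W$. It is a rational function of $x$ with no poles outside $\{0,\infty,1,-1\}$.

\begin{lem}\label{lF}
Let $X\in W_{\le E}$ and $X'\in W_{\le E'}$, and write $F=F_{\xi,u}$.

{\rm (1)} The Laurent expansion of $F(X,X';x)$ at $x=0$ is
$$\sum_{n\ge 0}x^{n-g}\,\xi\bigl(\Pi(X)P_n\Pi(X')u\bigr).$$

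{\rm (2)} $F(X,X';x)=x^{h-g}F(X',X;1/x)$.

{\rm (3)} $\ord_{\pm1}F(X,X';x)\ge -(E+E')$, and the coefficient of $(x-1)^{-E-E'}$ in the expansion at $x=1$ is
$\xi(u)\beta(X_E,X'_{E'})$.

{\rm (4)} If $u=\1$ and $\xi(C_2(V))=0$, then $\ord_{\pm1}F(X,X';x)\ge -(E+E'-h)$.
\end{lem}

\begin{proof}
By bilinearity we may take $X=a\otimes b$ and $X'=a'\otimes b'$ homogeneous, of weights $E$ and $E'$.

Expand $R$ for small $z_3,z_4$. Its part of total degree $n-g-E'$ in $(z_3,z_4)$ is the rational function
represented by
$$\xi\bigl(Y(a,z_1)Y(b,z_2)P_nY(a',z_3)Y(b',z_4)u\bigr).$$
This gives (1). Assertion (2) follows from commutativity and the fact that $R$ is homogeneous of degree $h-g-E-E'$.

By commutativity and associativity, the Laurent expansion of $R$ in $z_3-z_1$ and $z_4-z_2$ is
\begin{equation}\label{eope}
\sum_{m,n}(z_3-z_1)^{-m-1}(z_4-z_2)^{-n-1}\,\xi\bigl(Y(a'_ma,z_1)Y(b'_nb,z_2)u\bigr),
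\end{equation}
the coefficients being read as rational functions of $z_1,z_2$.
We substitute $(z_1,z_2)=(1,-1)$, $z_3-z_1=x-1$ and $z_4-z_2=-(x-1)$.
With $v=a'_ma$ and $v'=b'_nb$, the term indexed by $(m,n)$ is a constant multiple of
$$(x-1)^{-(E+E')+\wt v+\wt v'}.$$
The weights are nonnegative, and both vanish only when $v,v'\in\C\1$. This proves (3) at $x=1$.

Under the hypothesis of (4) we have $\xi T=0$. Hence
$$\xi(Y(v,z_1)Y(v',z_2)\1)=\xi(v_kv')(z_1-z_2)^{-k-1},\qquad k=\wt v+\wt v'-h-1.$$
If $\wt v+\wt v'<h$, then $k\le -2$, so that $v_kv'\in C_2(V)$ and the term vanishes. This proves (4) at $x=1$.
The estimates at $x=-1$ are obtained by interchanging $a'$ and $b'$ in (\ref{eope}).
\end{proof}

Counting zeros and poles now gives:

\begin{prop}\label{porders}
Let $\xi\in V_h^*$ be nonzero.

{\rm (1)} If $X,X'\in W_{\le E}$ and $\beta(X_E,X'_E)\ne 0$, then
$$s(X)+s(X')\le 4E,\qquad l_\xi(X)+l_\xi(X')\le 4E+2h.$$

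{\rm (2)} Assume that $\xi(C_2(V))=0$. If $X\in W_{\le E}$ and $X'\in W_{\le E'}$ satisfy
$s(X)+s(X')>2(E+E')-h$, then
$$\xi\bigl(\Pi(X)P_n\Pi(X')\1\bigr)=0\qquad\mbox{for all }n.$$
\end{prop}

\begin{proof}
(1) By Lemma \ref{lF}(3), the function $F_{\varepsilon,\1}(X,X';x)$ is nonzero and has poles of order at most $2E$ at $\pm1$.
By parts (1) and (2) of that lemma, it vanishes to order at least $s(X')$ at $0$ and at least $s(X)$ at $\infty$.
Now apply (\ref{edegree}). For the second inequality, choose $u\in V_h$ with $\xi(u)=1$.
The function $F_{\xi,u}(X,X';x)$ is again nonzero, with poles of order at most $2E$ at $\pm 1$.
Its order is at least $l_\xi(X)-h$ at $0$ and at least $l_\xi(X')-h$ at $\infty$, and (\ref{edegree}) applies.

(2) The function $F_{\xi,\1}(X,X';x)$ has order at least $s(X')$ at $0$ and at least $s(X)-h$ at $\infty$.
If it were nonzero, Lemma \ref{lF}(4) and (\ref{edegree}) would give $s(X)+s(X')-h\le 2(E+E'-h)$, contrary to the hypothesis.
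So it is zero, and the assertion follows from Lemma \ref{lF}(1).
\end{proof}

Apply Lemma \ref{ladapted} to the filtration $\{W_{\le E}\}$ and the map $X\mapsto\Pi(X)\1$.
We fix the resulting basis $\{X_i\}$ and integers $E_i$, and we put
$$s_i=s(X_i),\qquad \delta_i=2E_i-s_i.$$

\begin{cor}\label{cmean}
All $s_i$ are finite, and $\sum_{i:\,E_i=E}\delta_i\ge 0$ for every $E$.
If $V$ has convergent character, then $D(t)\ge 1$ for all $t>0$.
\end{cor}

\begin{proof}
The components $(X_i)_E$ with $E_i=E$ form a basis of $W_E$. By Lemma \ref{lbeta}, the matrix of $\beta$ in this basis has
nonzero determinant. So there is a permutation $\sigma$ of these indices with $\beta((X_i)_E,(X_{\sigma i})_E)\ne 0$ for all $i$.
Proposition \ref{porders}(1) gives $s_i+s_{\sigma i}\le 4E$, and summing over $i$ proves the first assertion.
Using $e^y\ge 1+y$ at each level $E$, we get
$$H(t)\ge\sum_ie^{-ts_i}=\sum_ie^{-2tE_i}e^{t\delta_i}\ge\sum_ie^{-2tE_i}=H(2t)^2. \qedhere$$
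\end{proof}

\section{The ratio $D(t)$ and $C_2$-cofiniteness}

In this section, we show that a nonzero component of $V/C_2(V)$ of weight $h$ keeps $D(2/h)$ away from $1$.
We keep the basis $\{X_i\}$ of Section 3.

\begin{thm}\label{tC2}
Assume that $V$ has convergent character. If $h\ge 1$ and $V_h\not\subset C_2(V)$, then $D(2/h)>32/31$.
\end{thm}

\begin{proof}
Choose a nonzero $\xi\in V_h^*$ with $\xi(C_2(V))=0$. Put
$$t=2/h,\qquad Z=H(t),\qquad Z_0=H(2t)^2=\sum_E(\dim W_E)e^{-2tE}.$$
Call an index $i$ {\em good} if $\delta_i<h/2$, and {\em bad} otherwise. Thus $i$ is bad exactly when $t\delta_i\ge 1$.
Let $b_E$ be the number of bad $i$ with $E_i=E$. Let $U_n\subset V_n$ be the span of the leading terms of
the vectors $\Pi(X_i)\1$ with $i$ good and $s_i=n$. Set
$$B=\sum_Eb_Ee^{-2tE},\qquad
\Delta=\sum_n(\dim V_n-\dim U_n)e^{-tn}=Z-\sum_{i\ {\rm good}}e^{-ts_i}.$$
The last equality holds because the leading terms are linearly independent.

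We first bound $B$ and $\Delta$ from above. Let $f(y)=e^y-1-y$, so that $f\ge 0$.
By Corollary \ref{cmean}, for every $E$,
$$\sum_{E_i=E}(e^{t\delta_i}-1)\ge\sum_{E_i=E}f(t\delta_i)\ge\sum_{E_i=E,\ i\ {\rm bad}}f(t\delta_i).$$
Multiplying by $e^{-2tE}$, summing over $E$, and using $\sum_ie^{-ts_i}\le Z$, we get
\begin{equation}\label{ebad}
\sum_{i\ {\rm bad}}e^{-2tE_i}f(t\delta_i)\le Z-Z_0.
\end{equation}
For $y\ge 1$ we have $f(y)\ge e-2$ and $1+y\le 2f(y)/(e-2)$, since $f(y)$ and $f(y)/(1+y)$ are increasing there.
The first of these inequalities and (\ref{ebad}) give
\begin{equation}\label{eB}
B\le\frac{Z-Z_0}{e-2}.
\end{equation}
Again by Corollary \ref{cmean},
$$\sum_{E_i=E,\ i\ {\rm good}}e^{t\delta_i}\ge\sum_{E_i=E,\ i\ {\rm good}}(1+t\delta_i)
\ge\dim W_E-\sum_{E_i=E,\ i\ {\rm bad}}(1+t\delta_i).$$
Hence $\sum_{i\ {\rm good}}e^{-ts_i}\ge Z_0-2(Z-Z_0)/(e-2)$ by (\ref{ebad}), that is,
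\begin{equation}\label{eDelta}
\Delta\le\frac{e}{e-2}(Z-Z_0).
\end{equation}

Next, we bound $\Delta$ from below. Let $K$ be the span of the $X_i$ with $i$ good.
If $i$ and $j$ are good, then $s_i+s_j>2(E_i+E_j)-h$. By Proposition \ref{porders}(2), the functional $\xi\circ\Pi(X_i)$
kills the leading term of $\Pi(X_j)\1$. Therefore $X\mapsto\xi\circ\Pi(X)$ is a linear map
$$K\longrightarrow\prod_nU_n^{\perp},$$
where $U_n^\perp\subset V_n^*$ is the annihilator of $U_n$.
Apply Lemma \ref{ladapted} to this map and the filtration $\{K\cap W_{\le E}\}$.
We obtain a basis $\{X'_k\}$ of $K$ and integers $E'_k$ such that, with $l_k=l_\xi(X'_k)$,
\begin{equation}\label{elk}
\sum_ke^{-tl_k}\le\Delta.
\end{equation}

Fix $E$. The components $(X'_k)_E$ with $E'_k=E$ form a basis of the span of the $(X_i)_E$ with $i$ good and $E_i=E$.
This subspace has codimension $b_E$ in $W_E$. By Lemma \ref{lbeta}, the restriction of $\beta$ to it has rank
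$r\ge\dim W_E-2b_E$. From a nonzero $r\times r$ minor we obtain a set $I$ of $r$ indices and an injective map $\sigma$ from $I$ to
$\{k\mid E'_k=E\}$ such that
$$\beta\bigl((X'_k)_E,(X'_{\sigma k})_E\bigr)\ne 0\qquad\mbox{for }k\in I.$$
By Proposition \ref{porders}(1), $l_k+l_{\sigma k}\le 4E+2h$. By convexity of the exponential function,
$$2\sum_{E'_k=E}e^{-tl_k}\ge\sum_{k\in I}\left(e^{-tl_k}+e^{-tl_{\sigma k}}\right)
\ge 2(\dim W_E-2b_E)\,e^{-t(2E+h)}.$$
Summing over $E$ and using (\ref{elk}) and $th=2$, we get
$$\Delta\ge e^{-2}(Z_0-2B).$$

Together with (\ref{eB}) and (\ref{eDelta}), this yields
$$Z_0\le e^2\Delta+2B\le\frac{e^3+2}{e-2}(Z-Z_0).$$
As $(e^3+2)/(e-2)<31$, we conclude that $Z/Z_0>32/31$.
\end{proof}

Since the spaces $V_h$ are finite-dimensional, we have:

\begin{cor}\label{cC2}
If $V$ has convergent character and $\limsup_{t\downarrow 0}D(t)<32/31$, then $V$ is $C_2$-cofinite.
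\end{cor}

\begin{rmk}
Sections 3 and 4 use only the operators $L(-1),L(0),L(1)$, and not the conformal vector itself.
So Theorem \ref{tC2} also holds for M\"obius vertex algebras of CFT type with finite-dimensional weight spaces and a
non-degenerate invariant form. We have not tried to optimize the constant $32/31$.
\end{rmk}

\section{Irreducible modules and holomorphic vertex operator algebras}

In this section, we repeat the count of zeros and poles with a module and its contragredient placed at $1$ and $-1$.
This bounds the number of irreducible modules. We then prove the main theorem.

Let $M$ be an irreducible ordinary $V$-module, with contragredient $M'=\bigoplus_nM(n)^*$.
By skew-symmetry and adjunction (see \cite[Chapter 5]{FHL}, \cite[Section 7]{HL}), and since $V$ is self-dual,
there is an intertwining operator $\Y(m,z):M'\to V\{z\}$ given by
$$(\Y(m,z)m',v)=\bigl\langle m',\ e^{z^{-1}L(-1)}Y_M(v,-z^{-1})\,e^{zL(1)}e^{\pi iL(0)}z^{-2L(0)}m\bigr\rangle.$$
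Using the real logarithm of $2$, define
$$\pi_M:M\otimes M'\to\overline{V},\qquad \pi_M(m\otimes m')=e^{-T}\Y(m,2)m'.$$
The operator $L(1)$ kills $M(0)$ and $M'(0)$, and it is adjoint to $L(-1)$. So there is a constant $\kappa_M\ne 0$ such that
\begin{equation}\label{etop}
(\pi_M(m\otimes m'),v)=\kappa_M\bigl\langle m',\ o\bigl((-2)^{L(0)}e^{-L(1)}v\bigr)m\bigr\rangle
\end{equation}
for $m\in M(0)$, $m'\in M'(0)$ and $v\in V$.

Let $w$ be a functional in $\bigoplus_nV_n^*$. By the Jacobi identity for $\Y$, the series
$$w\bigl(Y(a,z_1)Y(b,z_2)\pi_M(m\otimes m')\bigr)$$
converges for $|z_1|>|z_2|>1$ to a rational function with poles only at $z_1=z_2$ and $z_i=\pm 1$.
This function satisfies commutativity and associativity in $a$ and $b$, and its Laurent expansion at $(z_1,z_2)=(1,-1)$ is
\begin{equation}\label{emodope}
\sum_{i,j}(z_1-1)^{-i-1}(z_2+1)^{-j-1}\,w\bigl(\pi_M(a_im\otimes b_jm')\bigr).
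\end{equation}
These are the usual duality properties of a product of vertex operators and one intertwining operator, translated by $-1$.

Now let $M_1,\dots,M_N$ be pairwise non-isomorphic irreducible ordinary modules. Define
$$\pi=\sum_j\pi_{M_j}:\ \bigoplus_jM_j\otimes M_j'\to\overline{V}.$$

\begin{lem}\label{lmodorder}
Let $w=(\,\cdot\,,v)$ with $v\in V_{\le h}$, and let $k,p,q\in\N$.
For $a,b\in V_k$ and $Z\in\bigoplus_jM_j(p)\otimes M_j'(q)$, put
$$\gamma_w(a\otimes b,Z)=w\bigl(\pi((a_{k+p-1}\otimes b_{k+q-1})Z)\bigr),$$
and extend linearly to $X\in V_k\otimes V_k$. If $\gamma_w(X,Z)\ne 0$, then
$$s(X)+\ord\pi(Z)\le 2(2k+p+q)+h.$$
\end{lem}

\begin{proof}
For $X=a\otimes b$, let $R(z_1,z_2)$ be the rational function represented by $w(Y(a,z_1)Y(b,z_2)\pi(Z))$.
Put $F(x)=x^{2k}R(x,-x)$, and extend linearly in $X$.
By (\ref{emodope}) and commutativity, $F$ has poles of order at most $2k+p+q$ at $\pm 1$.
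The coefficient of $(x-1)^{-2k-p-q}$ is $(-1)^{k+q}\gamma_w(X,Z)$, so $F\ne 0$.

The expansion of $F$ at $\infty$ is
$$\sum_{g\le h}\ \sum_{n\ge 0}x^{g-n}\,w\bigl(P_g\Pi(X)P_n\pi(Z)\bigr).$$
Hence $\ord_\infty F\ge\ord\pi(Z)-h$.

For $u\in V$, let $G_u(z)$ be the rational function represented by $w(Y(u,z)\pi(Z))$. It is regular at $z=0$, and $G_{Tu}=G_u'$.
By associativity, for $X=a\otimes b$ and small $x\neq 0$,
$$R(x,-x)=\sum_n(2x)^{-n-1}G_{a_nb}(-x).$$
By Taylor's formula and the identity $\Pi(a\otimes b)\1=e^{-T}Y(a,2)b$, we obtain
$$F(x)=\sum_{n\ge 0}x^n\,G_{P_n\Pi(X)\1}(0).$$
This formula is linear in $X$, and it gives $\ord_0F\ge s(X)$. Now apply (\ref{edegree}).
\end{proof}

\begin{lem}\label{lrank}
Let $M$ be an irreducible ordinary module, $0\ne m'_0\in M'(0)$ and $k\in\N$. For some $p\le k$, the pairing
$$V_k\times M(p)\to\C,\qquad (a,m)\mapsto\langle m_0',a_{k+p-1}m\rangle$$
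has rank at least $\dim V_k/(2k+2)$.
\end{lem}

\begin{proof}
Let $I\subset V_k$ be the intersection of the left kernels of these pairings for $0\le p\le k$.
Choose $m_0\in M(0)$ with $\langle m_0',m_0\rangle=1$. For $a,a'\in I$, consider the rational function $F(z)$
represented by $z^k\langle m_0',Y_M(a',z)Y_M(a,1)m_0\rangle$. Its expansions at $\infty$ and at $0$ are
$$\sum_{p\ge 0}z^{-p}\langle m_0',a'_{k+p-1}a_{k-p-1}m_0\rangle,\qquad
\sum_{p\ge 0}z^{p}\langle m_0',a_{k+p-1}a'_{k-p-1}m_0\rangle .$$
So $F$ vanishes to order at least $k+1$ at both points. Its only possible pole is at $z=1$, of order at most $2k$.
Hence $F=0$. The coefficient of $(z-1)^{-2k}$ is $\varepsilon(Y(a',1)a)$, so $I$ is isotropic for the first form in Lemma \ref{lbeta}.
Thus $\dim I\le\frac12\dim V_k$, and the ranks of the $k+1$ pairings add up to at least $\frac12\dim V_k$.
\end{proof}

By Theorem \ref{tknown}(1) and the density theorem, there is an $h\in\N$ such that the map
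\begin{equation}\label{eonto}
o:\ V_{\le h}\longrightarrow\bigoplus_{j=1}^N\End M_j(0)
\end{equation}
is surjective.

\begin{prop}\label{prough}
Assume that $V$ has convergent character and that (\ref{eonto}) is surjective. Then, for all $k\in\N$ and $t>0$,
$$N\left(e^{-2tk}\dim V_k\right)^4\le 144\,(k+1)^6e^{th}H(t)^2.$$
\end{prop}

\begin{proof}
We may assume that $V_k\ne 0$ and $N\ge 1$. Choose nonzero $m_j\in M_j(0)$ and $m_j'\in M'_j(0)$.
The operator $(-2)^{L(0)}e^{-L(1)}$ maps $V_{\le h}$ onto itself. By (\ref{etop}) and (\ref{eonto}),
there are functionals $w_j=(\,\cdot\,,v_j)$ with $v_j\in V_{\le h}$ such that
$$w_j(\pi(m\otimes m'))=\delta_{ij}\langle m_j',m\rangle\langle m',m_j\rangle
\qquad\mbox{for }m\in M_i(0),\ m'\in M'_i(0),$$
where the right side means $0$ if $i\ne j$.

Apply Lemma \ref{lrank} to $(M_j,m_j')$ and to $(M_j',m_j)$. This gives integers $p_j,q_j\le k$.
There is a set $J$ of at least $N/(k+1)^2$ indices on which $(p_j,q_j)$ has a constant value $(p,q)$. Put
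$${\mathcal X}=\bigoplus_{j\in J}V_k\otimes V_k,\qquad {\mathcal Z}=\bigoplus_{j\in J}M_j(p)\otimes M_j'(q),\qquad
\rho=\left(\frac{\dim V_k}{2k+2}\right)^2.$$
Consider the pairing $\sum_{j\in J}\gamma_{w_j}(X^{(j)},Z)$ between $(X^{(j)})_{j\in J}\in{\mathcal X}$ and $Z\in{\mathcal Z}$.
It is block diagonal, and each block is the tensor product of two pairings from Lemma \ref{lrank}.
So its rank is at least $|J|\rho$.

For every real $y$ we have $\dim V_{\le y}\le e^{ty}H(t)$. Define real numbers $y,y'$ by
$$e^{ty}H(t)=\rho/3,\qquad e^{ty'}H(t)=|J|\rho/3.$$
The conditions $s(X^{(j)})>y$ for all $j\in J$ define a subspace of ${\mathcal X}$ of codimension at most $|J|\rho/3$.
The condition $\ord\pi(Z)>y'$ defines a subspace of ${\mathcal Z}$ of codimension at most $|J|\rho/3$.
The pairing therefore does not vanish on these two subspaces.
So there are $j$, $X$ and $Z$ with $\gamma_{w_j}(X,Z)\ne 0$, $s(X)>y$ and $\ord\pi(Z)>y'$.
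By Lemma \ref{lmodorder}, $y+y'<8k+h$. This means
$$|J|\rho^2<9\,e^{t(8k+h)}H(t)^2,$$
and the assertion follows.
\end{proof}

The polynomial factor can be removed by the standard device of taking tensor powers.

\begin{thm}\label{tmodules}
Assume that $V$ has convergent character. Then the number of isomorphism classes of irreducible ordinary $V$-modules
is at most $\liminf_{t\downarrow 0}D(t)^2$.
\end{thm}

\begin{proof}
Let $M_1,\dots,M_N$ and $h$ be as above, and fix $t>0$.
For $r\ge 1$, the vertex operator algebra $V^{\otimes r}$ is simple, self-dual and of CFT type, and its graded dimension is $H^r$.
It has the $N^r$ pairwise non-isomorphic irreducible modules $M_{j_1}\otimes\cdots\otimes M_{j_r}$ (see \cite[Section 4.7]{FHL}).
On their top levels, $o(v_1\otimes\cdots\otimes v_r)$ acts as $o(v_1)\otimes\cdots\otimes o(v_r)$.
So (\ref{eonto}) is surjective for these modules when $h$ is replaced by $rh$.

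The numbers $e^{-2tk}\dim(V^{\otimes r})_k/H(2t)^r$ form a probability distribution on the integers $k\ge 0$.
Its mean is $r\mu$, where $\mu=-H'(2t)/H(2t)<\infty$.
By Markov's inequality, there is a $k\le 2r\mu$ with
$$e^{-2tk}\dim(V^{\otimes r})_k\ge\frac{H(2t)^r}{2(2r\mu+1)}.$$
Proposition \ref{prough}, applied to $V^{\otimes r}$, gives
$$N^rH(2t)^{4r}\le 16\cdot144\,(2r\mu+1)^{10}e^{trh}H(t)^{2r}.$$
Taking $r$-th roots and letting $r\to\infty$, we get $N\le e^{th}D(t)^2$. Now let $t\downarrow 0$.
\end{proof}

It remains to exclude self-extensions of $V$.

\begin{lem}\label{lrational}
If $V$ is $C_2$-cofinite and $V$ is its only irreducible ordinary module up to isomorphism, then $V$ is holomorphic.
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{eclaim}
u\in V_1,\quad a_0u\in TV\ \mbox{ for all }a\in V\qquad\Longrightarrow\qquad u=0.
\end{equation}
By skew-symmetry, $u_0V\subset TV$. Since $L(1)u=0$, the operator $u_0$ commutes with $L(1)$ and $T$.
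So it preserves each $Q_k$, and (\ref{edec}) shows that $u_0=0$.
The commutator formula now gives $[u_1,a_n]=(u_1a)_n$. Hence $u_1$ induces a derivation of the algebra $V/C_2(V)$.
If $u\ne 0$, there is a $v\in V_1$ with $u_1v=\1$. The class of $v$ is nilpotent, because $V/C_2(V)$ is graded and finite-dimensional.
But a derivation of a nonzero commutative $\C$-algebra cannot send a nilpotent element to $1$. This proves (\ref{eclaim}).

By Theorem \ref{tknown}(1),(2), the algebra $A(V)$ is finite-dimensional, and its only irreducible module is $V_0$,
on which $o(a)=\varepsilon(a)$. In particular, the class of $\omega$ in $A(V)$ is nilpotent.
Thus $L(0)$ is nilpotent on $\Omega(M)$ for every weak module $M$.

Let $M$ be an admissible module, and let $S$ be the graded submodule generated by the kernel of $L(-1)$.
By Theorem \ref{tknown}(4), $S$ is a direct sum of copies of $V$. We must show that $S=M$.
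Suppose not. The lowest nonzero level of $M/S$ then contains a vector $\bar w\ne 0$ with $o(a)\bar w=\varepsilon(a)\bar w$ for all $a$.
For homogeneous $a$ and $n\ge\wt a$,
$$a_nL(-1)\bar w=L(-1)a_n\bar w+na_{n-1}\bar w=0.$$
So $L(-1)\bar w$ lies in $\Omega(M/S)$. It is also fixed by $L(0)$, hence it is zero.

Lift $\bar w$ to $w\in M$. Then $L(-1)w$, $L(0)w$ and all $a_0w$ lie in $S$.
After changing $w$ by an element of $S$, we may assume that $L(0)w\in S$ has weight zero.
Then $L(-1)L(0)w=0$, so that $L(-1)w$ has weight one.
Let $\varphi:S\to V$ be any module homomorphism, and put $u=\varphi(L(-1)w)\in V_1$.
For $a\in V$ we have $a_0u=T\varphi(a_0w)\in TV$. So $u=0$ by (\ref{eclaim}).
As $\varphi$ is arbitrary, $L(-1)w=0$. Thus $w\in S$, a contradiction.
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{tmain}
Let $V$ be a simple self-dual vertex operator algebra of CFT type with central charge $c$. The following are equivalent:
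\begin{itemize}
\item[{\rm (i)}] $V$ is $C_2$-cofinite and holomorphic;
\item[{\rm (ii)}] $\chi_V$ converges on the upper half plane and $\chi_V(-1/\tau)=\chi_V(\tau)$;
\item[{\rm (iii)}] $V$ has convergent character and $\limsup_{t\downarrow 0}H(t)/H(2t)^2<32/31$.
\end{itemize}
When these conditions hold, $V_n\subset C_2(V)$ for every positive integer $n\ge 8c$.
\end{thm}

\begin{proof}
Assume (i). By Theorem \ref{tknown}(3), $\chi_V(-1/\tau)$ is a scalar multiple of $\chi_V(\tau)$.
Since $\chi_V(i)\ne 0$, the scalar is $1$, and (ii) holds. By Lemma \ref{lS}, (ii) implies (iii).

Assume (iii). Then $V$ is $C_2$-cofinite by Corollary \ref{cC2}. As $(32/31)^2<2$, Theorem \ref{tmodules} shows that $V$ is the
only irreducible ordinary module. So (i) follows from Lemma \ref{lrational}.

Finally, suppose that $n\ge 1$ and $V_n\not\subset C_2(V)$. By Theorem \ref{tC2} and Lemma \ref{lS},
$$e^{c/(4n)}\ge D(2/n)>32/31.$$
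Since $\log(32/31)>1/32$, we get $n<8c$.
\end{proof}

For a simple vertex operator algebra of CFT type with $V_1=0$, self-duality is automatic.
So the theorem applies to any simple vertex operator algebra with one of the extremal characters of \cite{W}.
The first of these characters gives:

\begin{cor}
Every simple vertex operator algebra of central charge $24$ with character
$J(\tau)=q^{-1}+196884q+\cdots$ is $C_2$-cofinite and holomorphic.
\end{cor}

We also restate our inequalities in terms of asymptotic data in the sense of Kac and Wakimoto \cite{KW}.

\begin{cor}\label{casym}
Let $V$ be simple, self-dual and of CFT type. Suppose that $H(t)\sim A\,e^{G/t}$ as $t\downarrow 0$, where $A>0$ and $G$ are real.
Then $A\le 1$, and $V$ has at most $A^{-2}$ irreducible ordinary modules up to isomorphism.
If $A>31/32$, then $A=1$ and $V$ is $C_2$-cofinite and holomorphic.
\end{cor}

\begin{proof}
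We have $D(t)\to 1/A$. Apply Corollary \ref{cmean}, Theorem \ref{tmodules}, Theorem \ref{tmain} and Lemma \ref{lS}.
\end{proof}

The bound $A^{-2}$ is attained by the vertex operator algebra of every positive definite even lattice $L$.
It has $\det L$ irreducible modules, and $A=(\det L)^{-1/2}$.

\begin{rmk}
By Theorem \ref{tmain}, the known classification results hold with (\ref{eS}) in place of
$C_2$-cofiniteness and holomorphicity. Thus, let $V$ be simple, self-dual and of CFT type, and assume (\ref{eS}).
If $c=8$ or $16$, then $V$ is the vertex operator algebra of an even unimodular lattice \cite{DM2}.
If $c=24$ and $V_1\ne 0$, then $V$ is one of the $70$ algebras of Schellekens' list with nonzero weight one space
(see \cite{EMS}, \cite{HM} and the references there).
\end{rmk}

\begin{rmk}
Some hypothesis like simplicity is necessary. Decompose the moonshine module into the eigenspaces $V^+\oplus V^-$ of an involution,
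and replace the products $V^-\times V^-$ by zero. The result is a vertex operator algebra with character $J$ which is not holomorphic.
Also, invariance under a congruence subgroup does not imply $C_2$-cofiniteness.
The simple affine vertex operator algebra of $sl_2$ at level $-1/2$ has such a character \cite{KW},
but it has infinitely many irreducible admissible modules \cite{AM}.
\end{rmk}

\begin{rmk}
We have not proved the conjecture that every rational vertex operator algebra is $C_2$-cofinite.
For simple algebras of CFT type, it is reduced in \cite{DGRZ} to finite strong generation.
For a self-dual holomorphic $V$ of CFT type, Theorem \ref{tmain} reduces it instead to the numerical condition (iii).
\end{rmk}

\end{document}
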